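\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\G{{\mathbb G}}
\def\cP{{\mathcal P}}
\def\cL{{\mathcal L}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\fu{{\mathfrak u}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\GL{\mathrm{GL}}
\def\NS{\mathrm{NS}}
\def\H{\mathrm{H}}
\def\per{\mathrm{per}}
\def\sep{\mathrm{sep}}
\def\et{{\mathrm{\acute et}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title[A period theorem for 1-motives]
{A period theorem for totally degenerate 1-motives in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
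\begin{abstract}
Let $K$ be a global field of characteristic $p$. For any abelian variety
over $K$ with totally degenerate reduction at a place, we prove that all
algebraic relations between its periods come from multiplicative relations.
We prove the same for 1-motives, including periods of the third kind, and
compute the transcendence degree. We give applications to values of the
Jacobi theta function and to K3 surfaces.
\end{abstract}

\maketitle

\section{Introduction}
Let $p$ be a prime and let $L$ be a finite extension of $\F_p((t))$, with
valuation $v$ and an algebraic closure $\bar L$. For a subfield $F\subset L$
we denote by $\bar F$ and $F_\sep$ its algebraic and separable closures in
$\bar L$, and put $\Gal(F)=\Gal(F_\sep/F)$.

Let $K\subset L$ be a finitely generated field and let $A\ne0$ be an abelian
variety over $K$. We write $A^t$ for the dual variety and $\cP$ for the
Poincar\'e bundle on $A\times A^t$. We call $A$ {\sl totally degenerate} if
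the identity component of its reduction at $v$ is a split torus. Then over
$L$ there is a rigid analytic uniformisation $A=T/Y$, where $T$ is a split
torus and $Y\subset T(L)$ is a lattice, see \cite{BL}. Tate curves and
Jacobians of Mumford curves are examples. Let $X$ be the character group of
$T$. The elements $x(y)\in L^*$, where $x\in X$ and $y\in Y$, are the
{\sl periods} of $A$. They generate a subgroup $\Gamma(A)\subset L^*$.

More generally, let $M=[\Z^r\to G]$ be a 1-motive over $K$, where $G$ is an
extension of $A$ by $\G_m^s$, see \cite[Sect. 10]{De}. We call $M$ totally
degenerate if $A$ is. Then $G=\tilde T/Y$ over $L$, where the split torus
$\tilde T$ is an extension of $T$ by $\G_m^s$, see \cite[Sect. 4]{Ra}. Let
$\Lambda=\Z^r\times_{G(L)}\tilde T(L)$ and let $\Lambda'$ be the character
group of $\tilde T$. We have exact sequences
$$0\to Y\to\Lambda\to\Z^r\to0,\qquad 0\to X\to\Lambda'\to\Z^s\to0.$$
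Evaluation of characters gives a homomorphism
$$\per:\Lambda\otimes\Lambda'\to L^*,$$
whose image $\Gamma(M)$ is the {\sl group of periods} of $M$. Let
$P_1,\dots,P_r\in A(K)$ be the images of the basis of $\Z^r$, and let
$Q_1,\dots,Q_s\in A^t(K)$ be the points that classify $G$. The group
$\Gamma(M)$ is generated by $\Gamma(A)$, by the coordinates of the
{\sl logarithms} of the $P_i$ and $Q_j$ (their preimages in the uniformising
tori), and by $rs$ periods of the {\sl third kind}.

Let $B$ be the identity component of the Zariski closure of the group
generated by
$$R=(P_1,\dots,P_r,Q_1,\dots,Q_s)\in A^r\times(A^t)^s.$$
It is an abelian variety over $K$. Let $\cL_{ij}$ be the pull-back of $\cP$
to $B$ by the projections to the $i$-th copy of $A$ and the $j$-th copy of
$A^t$. Let $\tau(M)$ be the rank of the subgroup of the N\'eron--Severi group
$\NS(B)$ generated by the $\cL_{ij}$. We define
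$$\delta(M)=\rk\Gamma(A)+\dim B+\tau(M).$$

In characteristic zero the algebraic relations between the periods of a
1-motive are the subject of Grothendieck's period conjecture, and of
Andr\'e's extension of it to transcendental ground fields
\cite[Ch. 23]{An}, \cite{Be1}. The variety $B$ and the bundles $\cL_{ij}$
enter there through the unipotent radical of the motivic Galois group
\cite{Be2,BP}. The transcendence of the Tate period over a number field,
conjectured by Mahler and Manin, was proved in \cite{BDGP}.

For global fields of characteristic $p$, J.F.~Voloch \cite{Vo} proved that
the period of a Tate curve and the logarithms of its algebraic points of
infinite order are transcendental. D.~Thakur \cite{Th} gave a second proof
for the period, using automata. The period conjecture for $t$-motives, proved
by M.~Papanikolas \cite{Pap}, concerns a different class of numbers. For
results of Ax--Schanuel type in characteristic $p$ see \cite{Ko},
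\cite{BNS} and \cite{GF}; the last paper also deals with the elliptic
$j$-invariant. As far as we know, the algebraic relations have not been
determined for the periods of abelian varieties of arbitrary dimension, nor
for periods of the third kind.

We settle this problem for all totally degenerate 1-motives. The first
theorem below is the analogue of Andr\'e's conjecture and the second is the
analogue of Grothendieck's. All statements of this introduction are proved in
Section \ref{final}.

\begin{thm}\label{andre}
Let $K\subset L$ be a finitely generated field, and let $M$ be a totally
degenerate 1-motive over $K$. Then
$$\trdeg_{\F_p}K(\Gamma(M))\geq\delta(M)+1.$$
\end{thm}

\begin{thm}\label{groth}
Let $K\subset L$ be a global field, and let $M$ be a totally degenerate
1-motive over $K$. Then
$$\trdeg_K K(\Gamma(M))=\delta(M).$$
Elements of $\Gamma(M)$ that are multiplicatively independent modulo
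$\bar K^*$ are algebraically independent over $K$. So are any
multiplicatively independent elements of $\Gamma(A)$.
\end{thm}

A polarisation shows that $\rk\Gamma(A)\le g(g+1)/2$, where $g=\dim A$. This
bound is attained under a genericity condition.

\begin{cor}\label{generic}
Let $K\subset L$ be a global field, and let $A$ be a totally degenerate
abelian variety of dimension $g$ over $K$ with $\End(A_{\bar K})=\Z$. Suppose
that at some place of good ordinary reduction the eigenvalues of Frobenius
generate a group of rank $g+1$. Then $\trdeg_KK(\Gamma(A))=g(g+1)/2$.
\end{cor}

Theorem \ref{andre} also applies when the periods are algebraic and the
variety is not. For $q\in L^*$ with $v(q)>0$ we put
$$\Pi=\prod_{n\ge1}(1-q^n),\qquad
\Theta(u)=\sum_{n\in\Z}(-1)^nq^{n(n-1)/2}u^n.$$

\begin{cor}\label{theta}
Let $u_1,\dots,u_r\in L^*$ be algebraic over $\F_p(q)$, and suppose that
$q,u_1,\dots,u_r$ are multiplicatively independent. Then the $(r+1)(r+2)/2$
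elements
$$\Pi,\qquad\Theta(u_i)\quad(1\le i\le r),\qquad
\Theta(u_iu_j)\quad(1\le i\le j\le r)$$
are algebraically independent over $\F_p(q)$.
\end{cor}

Let $\ell\ne p$ be a prime. A K3 surface $S$ over $L$ is {\sl maximally
degenerate} if the logarithm of the unipotent part of inertia on
$\H^2_\et(S_{\bar L},\Q_\ell)$ has non-zero square. For a polarisation of
degree prime to $p$, its Kuga--Satake variety is then totally degenerate
after a finite extension, see Section \ref{k3}. By the periods of $S$ we mean
the periods of this abelian variety.

\begin{thm}\label{k3thm}
Let $K\subset L$ be a global field of odd characteristic $p$. Let $S$ be a K3
surface over $K$ with a polarisation of degree prime to $p$, maximally
degenerate over $L$. If $\rho$ is the geometric Picard number of $S$, then
the periods of $S$ generate an extension of $\bar K$ of transcendence degree
$20-\rho$.
\end{thm}

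The proofs compare $\per$ with the extension class of the $p$-divisible group
of $M$. The two agree over $L_\sep$, and a statement in the style of Ax
\cite{Ax} bounds the rank of their difference by the transcendence degree. A
lower bound for this rank comes from the Galois action. The idea of proving
transcendence through the Galois theory of torsion points is Voloch's
\cite{Vo}. To control this action we use de Jong's $p$-adic Tate conjecture
\cite{dJ} and theorems of D'Addezio \cite{DA} and Ambrosi \cite{Amb}.

\section{Multiplicative groups of fields}
For a field $E$ of characteristic $p$ we write
$$\widehat{E^*}=\varprojlim E^*/E^{*p^n}.$$
This is a $p$-adically separated $\Z_p$-module. Since $E^*$ has no
$p$-torsion, $\widehat{E^*}$ is torsion-free and
$\widehat{E^*}/p=E^*/E^{*p}$. If $E'/E$ is a separable extension, then
$E\cap E'^{p^n}=E^{p^n}$, so the map $\widehat{E^*}\to\widehat{E'^*}$ is
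injective.

Put $\Omega=L_\sep$. The minimal polynomial over $L$ of an element of
$\Omega^{p^n}$ has coefficients in $L\cap\Omega^{p^n}=L^{p^n}$. The field
$\bigcap_nL^{p^n}$ is finite, hence
$$\bigcap_n\Omega^{p^n}=\bar\F_p.\eqno{(1)}$$

The next statement is modelled on Ax's theorem \cite{Ax} and on Kowalski's
versions of it in positive characteristic \cite{Ko}. As in those papers, one
shows that a linear relation between logarithmic forms has constant
coefficients.

\begin{prop}\label{ax}
Let $F\subset L$ be a finitely generated field of transcendence degree
$d\ge1$ over $\F_p$, and let $E=F_\sep$. Then the kernel $H$ of
$\widehat{E^*}\to\widehat{\Omega^*}$ is a free $\Z_p$-module of rank at most
$d-1$.
\end{prop}
\begin{proof}
As $\widehat{\Omega^*}$ is torsion-free, $H/p$ embeds in $E^*/E^{*p}$. Since
$H$ is torsion-free and $p$-adically separated, it suffices to prove that
$\dim_{\F_p}H/p\le d-1$. Take $\theta_1,\dots,\theta_h\in H$ with linearly
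independent images in $E^*/E^{*p}$. Let $a_{i,n}\in E^*$ represent $\theta_i$
modulo $p^n$-th powers, and define
$$E_n=E^{p^n}(a_{1,n},\dots,a_{h,n}).$$
Thus $E_0=E$, and $E_n\subset\Omega^{p^n}$ because $\theta_i\in H$. Since
$a_{i,n+1}/a_{i,n}\in E^{p^n}$, we have
$$E_{n+1}=E_n^p(a_{1,n+1},\dots,a_{h,n+1})\subset E_n.$$
The extension $E/E_n$ is finite, so $[E_n:E_n^p]=[E:E^p]=p^d$.

Consider the forms $\omega_{i,n}=\dlog a_{i,n+1}$ in the space of absolute
K\"ahler differentials of $E_n$. Let $e_n$ be the dimension of their span
over $E_n$. Then $[E_{n+1}:E_n^p]=p^{e_n}$, that is,
$$[E_n:E_{n+1}]=p^{d-e_n}.$$
The map on differentials induced by $E_{n+1}\subset E_n$ sends
$\omega_{i,n+1}$ to $\omega_{i,n}$, since $a_{i,n+2}/a_{i,n+1}\in E_n^p$.
Hence a linear relation at level $n+1$ gives the same relation at level $n$.
In particular $e_n\le e_{n+1}$, so there are $e$ and $n_0$ such that $e_n=e$
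for $n\ge n_0$. By (1) we have $\bigcap_nE_n=\bar\F_p$. So the sequence $E_n$
is not stationary, and $e\le d-1$.

Suppose that $h>e$. After renumbering, $\omega_{1,n},\dots,\omega_{e,n}$ are
linearly independent for $n=n_0$, hence for all $n\ge n_0$. For these $n$
there are unique $c_{i,n}\in E_n$ such that
$$\omega_{h,n}=\sum_{i=1}^ec_{i,n}\,\omega_{i,n}.$$
By uniqueness $c_i=c_{i,n}$ does not depend on $n$, so
$c_i\in\bigcap_nE_n=\bar\F_p$. The Cartier operator fixes logarithmic forms.
Applying it to our relation we get $c_i^{1/p}=c_i$, so $c_i\in\F_p$. Lift the
$c_i$ to integers. Then $a_{h,n_0+1}\prod_{i\le e}a_{i,n_0+1}^{-c_i}$ has
zero differential in $E_{n_0}$, so it is a $p$-th power in $E_{n_0}\subset E$.
This contradicts the choice of the $\theta_i$. Hence $h\le e\le d-1$.
\end{proof}

\begin{lem}\label{free}
Let $F$ be a field finitely generated over $\F_p$, let $E=F_\sep$, and let
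$\Gamma\subset F^*$ be a finitely generated subgroup. Then
$\Gamma\otimes\Z_p\to\widehat{E^*}$ is injective.
\end{lem}
\begin{proof}
The torsion subgroup of $F^*$ is finite of order prime to $p$. The quotient
embeds in the group of divisors of a normal projective model of $F$, so it is
free. Thus $\Gamma$ lies in a finitely generated direct summand of $F^*$. It
follows that $\Gamma\otimes\Z_p$ embeds in $\widehat{F^*}$, which embeds in
$\widehat{E^*}$.
\end{proof}

\section{Abelian varieties}
For an abelian variety $A$ over $F$ we write
$$V_p(A)=\big(\varprojlim A(\bar F)[p^n]\big)\otimes_{\Z_p}\Q_p.$$
This is a $\Gal(F)$-module, of dimension $\dim A$ when $A$ is ordinary.
Dividing points by powers of $p$ gives the Kummer map
$$A(F)\otimes\Q_p\to\H^1(F,V_p(A)).\eqno{(2)}$$

We recall some standard properties of a totally degenerate variety $A=T/Y$,
see \cite{BL} and \cite[Ch. II, III]{FC}. It is ordinary, and
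$V_p(A)=Y\otimes\Q_p$. Its abelian subvarieties are totally degenerate. Its
dual is $A^t=T^t/X$, where $T^t$ is the torus with character group $Y$.
Homomorphisms $T/Y\to T'/Y'$ correspond to homomorphisms of tori that send
$Y$ to $Y'$. They are determined by their restrictions to $Y$, because $Y$ is
Zariski dense in $T$. In particular,
$$\End(A)\otimes\Q_p\ \text{ acts faithfully on }\ V_p(A).\eqno{(3)}$$

The monodromy pairing $\mu_A(y,x)=v(x(y))$ on $Y\times X$ is non-degenerate.
It extends to a perfect pairing
$$\mu_A:V_p(A)\times V_p(A^t)\to\Q_p.$$
Dual homomorphisms are adjoint for these pairings. A line bundle $\cL$ on $A$
defines a homomorphism $\varphi_\cL:A\to A^t$, and the form
$\mu_A(y,\varphi_\cL y')$ is symmetric. We put
$h_\cL(y)=\mu_A(y,\varphi_\cL y)$. It follows that $\cL\mapsto h_\cL$
commutes with pull-backs, and that it {\sl embeds} $\NS(A)\otimes\Q_p$ in the
space of quadratic forms on $V_p(A)$. For the Poincar\'e bundle we have
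$$h_\cP(y,x)=2\mu_A(y,x).\eqno{(4)}$$

\begin{lem}\label{weights}
Let $A$ be an ordinary abelian variety over a field $F$ finitely generated
over $\F_p$. Then no quotient of the $\Gal(F)$-module
$V_p(A)\otimes V_p(A^t)$ contains a non-zero invariant vector.
\end{lem}
\begin{proof}
Extend $A$ to an ordinary abelian scheme over a smooth variety with function
field $F$, and take a closed point with residue field $k$. The eigenvalues of
its Frobenius on $V_p(A)$ and $V_p(A^t)$ are Weil numbers of absolute value
$|k|^{1/2}$. So $1$ is not an eigenvalue on the tensor product.
\end{proof}

The following is a consequence of the work of de Jong \cite{dJ}, Tsuzuki
\cite{Ts} and D'Addezio \cite{DA}. The argument is the one used by Ambrosi
\cite{Amb} to construct idempotents.

\begin{prop}\label{idem}
Let $A$ be an ordinary abelian variety over a field $F$ finitely generated
over $\F_p$. Then every $\Gal(F)$-submodule $W\subset V_p(A)$ is the kernel
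of an idempotent of $\End(A)\otimes\Q_p$ acting on $V_p(A)$. In particular,
$V_p(A)$ is semisimple.
\end{prop}
\begin{proof}
We may assume that $W\ne V_p(A)$. Extend $A$ to an ordinary abelian scheme
over a smooth variety, and let $\cM$ be its contravariant Dieudonn\'e
$F$-isocrystal. We use three known facts.

(a) $\cM$ is overconvergent, and is semisimple as an overconvergent
$F$-isocrystal, see \cite{Pal} and \cite[Sect. 1.4.2]{Amb}.

(b) Every endomorphism of $\cM$ comes from $\End(A)\otimes\Q_p$. This follows
from the full faithfulness of the Dieudonn\'e functor and
\cite[Thm. 2.6]{dJ}.

(c) Let $\cN\subset\cM$ be a non-zero sub-$F$-isocrystal, and let $\bar\cN$
be the smallest overconvergent subobject of $\cM$ containing it. Then $\cN$
and $\bar\cN$ have the same first step of the slope filtration
\cite[Thm. 1.2.2]{DA}.

The unit-root part of $\cM$ corresponds to the Galois module dual to
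$V_p(A)$. Let $\cN$ be its subobject corresponding to the annihilator
$W^\perp$ of $W$. By (c) the unit-root part of $\bar\cN$ is $\cN$. By (a)
there is a projector of $\cM$ onto $\bar\cN$, and by (b) it comes from an
idempotent $e\in\End(A)\otimes\Q_p$. The image of $e$ on the dual of $V_p(A)$
is $W^\perp$, so its kernel on $V_p(A)$ is $W$.
\end{proof}

We also need the following result of Ambrosi \cite[Thm. 3.1.2 (1)]{Amb}.

\begin{thm}\label{ambrosi}
Let $A$ be an abelian variety over a field $F$ finitely generated over
$\F_p$, such that every simple isogeny factor of $A$ has an $F$-point of
infinite order. If the map {\rm (2)} is not injective, then some non-zero
idempotent of $\End(A)\otimes\Q_p$ acts as zero on $V_p(A)$.
\end{thm}

Together these give a $p$-adic form of the Kummer theory of Bashmakov and
Ribet \cite{Ri}.

\begin{cor}\label{kummer}
Let $F\subset L$ be a finitely generated field, and let $B$ be a totally
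degenerate abelian variety over $F$. Let $R\in B(F)$ generate a Zariski dense
subgroup. If $W\subset V_p(B)$ is a $\Gal(F)$-submodule such that the Kummer
class of $R$ vanishes in $\H^1(F,V_p(B)/W)$, then $W=V_p(B)$.
\end{cor}
\begin{proof}
The image of $R$ in any non-zero quotient of $B$ has infinite order. So by
(3) and Theorem \ref{ambrosi} the Kummer map of $B$ is injective. Let
$e\in\End(B)\otimes\Q_p$ be an idempotent with kernel $W$. The class of $R$
comes from $\H^1(F,W)$, so it is killed by $e$. Hence $eR=0$ in
$B(F)\otimes\Q_p$. By the density assumption the map $\End(B)\to B(F)$ given
by $f\mapsto fR$ is injective, and it stays injective after tensoring with
$\Q_p$. Thus $e=0$.
\end{proof}

\section{1-motives and the Serre--Tate pairing}
Let $M=[\Z^r\to G]$ be a totally degenerate 1-motive over a finitely
generated field $F\subset L$, and let $E=F_\sep$. The finite group scheme
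$M[p^n]$ is the group of pairs $(c,z)\in\Z^r\times G$ such that $p^nz$ is the
image of $c$, modulo the pairs $(p^nc,\text{image of }c)$. These form a
$p$-divisible group, whose Cartier dual is the $p$-divisible group of the
dual 1-motive \cite[Sect. 10]{De}, \cite{Ra}.

Since $A$ is ordinary, the connected part of $M[p^\infty]$ is of
multiplicative type. Let $U'$ be its character module, and let $U$ be the
Tate module of the \'etale quotient. Then $U'$ is the \'etale Tate module of
the dual 1-motive. We write $U_\Q$ for $U\otimes_{\Z_p}\Q_p$, and similarly
for other $\Z_p$-modules. We have extensions of $\Gal(F)$-modules
$$0\to V_p(A)\to U_\Q\to\Q_p^r\to0,\qquad
0\to V_p(A^t)\to U'_\Q\to\Q_p^s\to0,\eqno{(5)}$$
given by the Kummer classes of the $P_i$ and of the $Q_j$, respectively. (The
other sign convention for duality replaces all $Q_j$ by $-Q_j$, which does
not change $\delta(M)$.)

Over $E$, the preimage in $M[p^n]$ of an element of $U/p^n$ is a torsor under
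$\Hom(U',\mu_{p^n})$. Pushing it out by an element of $U'$ gives a class in
the flat cohomology group $\H^1(E,\mu_{p^n})=E^*/E^{*p^n}$. In the limit we
obtain the {\sl Serre--Tate pairing}
$$\kappa:U\otimes_{\Z_p}U'\to\widehat{E^*},$$
compare \cite{Ka}. By transport of structure it is $\Gal(F)$-equivariant.

\begin{lem}\label{local}
The uniformisation of $M$ gives identifications $U=\Lambda\otimes\Z_p$ and
$U'=\Lambda'\otimes\Z_p$ under which $\kappa$ and $\per$ induce the same map
to $\widehat{\Omega^*}$. If $\sum y_i\otimes x_i\in V_p(A)\otimes V_p(A^t)$
is killed by $\kappa$, then $\sum\mu_A(y_i,x_i)=0$.
\end{lem}
\begin{proof}
The map $\tilde T\to G$ is a surjective local isomorphism with kernel $Y$. So
it identifies $M[p^n]$ over $L$ with the corresponding group scheme of the
1-motive $[\Lambda\to\tilde T]$, see \cite[Sect. 4.2]{Ra}. The latter is an
extension of $\Lambda/p^n$ by $\tilde T[p^n]$. In it the preimage of
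$\lambda$ is the scheme of $p^n$-th roots of the image of $\lambda$ in
$\tilde T$. Its push-out by $\lambda'\in\Lambda'$ is the torsor of $p^n$-th
roots of $\per(\lambda\otimes\lambda')$. This proves the first statement.

The uniformisation is compatible with duality \cite[Ch. III, Sect. 7]{FC}. So
our identifications restrict to $V_p(A)=Y\otimes\Q_p$ and, up to sign, to
$V_p(A^t)=X\otimes\Q_p$. If $\kappa(m)=0$, then $\per(m)$ vanishes in
$\widehat{\Omega^*}_\Q$, hence in $\widehat{L^*}_\Q$. Applying the valuation
gives the second statement.
\end{proof}

When $F$ contains $\Gamma(M)$, the map $\per$ extends linearly to a map
$U\otimes U'\to\widehat{E^*}$. The next proposition shows that over $E$ it is
far from $\kappa$.

\begin{prop}\label{lower}
Suppose that $\Gamma(M)\subset F^*$. Then the image of
$\per-\kappa:U\otimes U'\to\widehat{E^*}$ has rank at least $\delta(M)$.
\end{prop}
\begin{proof}
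Lift the bases of $\Q_p^r$ and $\Q_p^s$ in (5) to elements $\nu_i\in U_\Q$
and $\nu'_j\in U'_\Q$. Put
$$\nu=(\nu_1,\dots,\nu_r,\nu'_1,\dots,\nu'_s)\in U_\Q^r\oplus(U'_\Q)^s.$$
The cocycle $g\mapsto g\nu-\nu$ represents the Kummer class of $R$. Choose
$n\ge1$ with $nR\in B(F)$; then $nR$ generates a Zariski dense subgroup of
$B$. After changing the lifts, we can assume that the cocycle takes values in
$V_p(B)$ and represents $1/n$ times the Kummer class of $nR$ in
$\H^1(F,V_p(B))$. Thus $\cE=V_p(B)+\Q_p\nu$ is a Galois-stable subspace.

Let $\cG$ be the Zariski closure of the image of $\Gal(F)$ in
$\GL(U_\Q)\times\GL(U'_\Q)$. Let $\cG_1$ be the kernel of its action on
$V_p(A)\oplus V_p(A^t)$. The map $g\mapsto g\nu-\nu$ identifies $\cG_1$ with
an algebraic subgroup of $V_p(B)$, that is, with a subspace $W$. It is
Galois-stable because $\cG_1$ is normal. By Proposition \ref{idem} the group
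$\cG/\cG_1$ has a faithful semisimple representation, so it is reductive. It
acts on $\cE/W$, which is therefore semisimple. So the Kummer class of $nR$
vanishes in $\H^1(F,V_p(B)/W)$, and Corollary \ref{kummer} gives $W=V_p(B)$.
In other words, for every $b=(b_i,b'_j)\in V_p(B)$ there is an element
$g_b\in\cG(\Q_p)$ that acts trivially on $V_p(A)$ and $V_p(A^t)$ and
satisfies
$$g_b\nu_i=\nu_i+b_i,\qquad g_b\nu'_j=\nu'_j+b'_j.$$

Let $N\subset U_\Q\otimes U'_\Q$ be the kernel of $\per-\kappa$, and let
$m\in N$. Since $\Gamma(M)\subset F^*$, the element $\kappa(m)=\per(m)$ is
Galois-invariant. Hence $gm-m\in\ker\kappa$ for all $g\in\Gal(F)$. This is a
Zariski closed condition on $g$, so
$$g_bm-m\in\ker\kappa\quad\text{for all }b\in V_p(B).\eqno{(6)}$$
Write
$$m=\sum_{i,j}m_{ij}\,\nu_i\otimes\nu'_j+\sum_i\nu_i\otimes x_i
+\sum_jy_j\otimes\nu'_j+m_0,$$
where $m_{ij}\in\Q_p$, $x_i\in V_p(A^t)$, $y_j\in V_p(A)$ and
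$m_0\in V_p(A)\otimes V_p(A^t)$. This corresponds to a filtration of
$U_\Q\otimes U'_\Q$ with successive quotients
$$\Q_p^{rs},\qquad V_p(A^t)^r\oplus V_p(A)^s,\qquad V_p(A)\otimes V_p(A^t).$$
The codimension of $N$ is the sum of the codimensions of its three graded
pieces. We estimate them in turn.

By (6), $\kappa$ kills
$g_bm+g_{-b}m-2m=2\sum m_{ij}\,b_i\otimes b'_j$. Lemma \ref{local} and (4)
give
$$\sum_{i,j}m_{ij}\,h_{\cL_{ij}}(b)=2\sum_{i,j}m_{ij}\,\mu_A(b_i,b'_j)=0$$
for all $b\in V_p(B)$. Hence $\sum m_{ij}\cL_{ij}=0$ in $\NS(B)\otimes\Q_p$.
So the first piece has codimension at least $\tau(M)$.

Suppose that all $m_{ij}$ are zero. Then
$g_bm-m=\sum b_i\otimes x_i+\sum y_j\otimes b'_j$, and so
$$\sum_i\mu_A(b_i,x_i)+\sum_j\mu_A(y_j,b'_j)=0$$
for all $b\in V_p(B)$. Since $\mu_A$ is perfect, the second piece has
codimension at least $\dim V_p(B)=\dim B$.

Finally, suppose that $m=m_0$. Then $\kappa(m)$ is an invariant vector in a
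quotient of $V_p(A)\otimes V_p(A^t)$. By Lemma \ref{weights} it is zero, so
$\per(m)=0$. By Lemma \ref{free} the kernel of $\per$ on
$Y\otimes X\otimes\Q_p$ has codimension $\rk\Gamma(A)$. So the third piece
has at least this codimension.
\end{proof}

The opposite inequality comes from explicit multiplicative relations. Note
that for a subfield $K\subset L$ the group $\bar L^*/\bar K^*$ is a
$\Q$-vector space.

\begin{prop}\label{upper}
Let $M$ be a totally degenerate 1-motive over $K\subset L$. Then $\Gamma(M)$
spans a subspace of $\bar L^*/\bar K^*$ of dimension at most $\delta(M)$.
\end{prop}
\begin{proof}
Let $\cP^\times$ be the Poincar\'e biextension. The group $G$ is the fibre
product over $A$ of the restrictions of $\cP^\times$ to the $A\times Q_j$. So
the map $\Z^r\to G$ is given by $K$-points $\psi_{ij}$ of $\cP^\times$ above
$(P_i,Q_j)$. The pull-back of $\cP^\times$ to $T\times T^t$ has an analytic
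trivialisation $\varepsilon$ as a biextension, and
$$\varepsilon(yu,xu')=\varepsilon(u,u')\cdot
\big(x(u)\,y(u')\,x(y)\big)^{\pm1}\eqno{(7)}$$
for $y\in Y$ and $x\in X$, see \cite{BL}. Choose logarithms $u_i\in T(L)$ of
$P_i$ and $u'_j\in T^t(L)$ of $Q_j$. The maps $\varepsilon(\,\cdot\,,u'_j)$
identify $\tilde T$ with $T\times\G_m^s$. Thus $\Gamma(M)$ is generated by
$\Gamma(A)$, the elements $x(u_i)$ and $y(u'_j)$, and the ratios
$$w_{ij}=\psi_{ij}/\varepsilon(u_i,u'_j).$$

Choose $n\ge1$ with $nR\in B(K)$. Let $T_B$ be the torus that uniformises
$B$, and let $z\in T_B(L)$ be a logarithm of $nR$. Its image $(z_i,z'_j)$ in
$T^r\times(T^t)^s$ differs from $(u_i^n,{u'_j}^n)$ by an element of
$Y^r\times X^s$. Let $D\subset\bar L^*/\bar K^*$ be the span of $\Gamma(A)$
and of the values at $z$ of the characters of $T_B$. Then
$\dim D\le\rk\Gamma(A)+\dim B$, and $D$ contains all $x(u_i)$ and $y(u'_j)$.

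Applying multiplication by $n$ for both group laws of $\cP^\times$ to
$\psi_{ij}$ gives a $K$-point $\psi'_{ij}$ above $(nP_i,nQ_j)$. By (7) we
have
$$w_{ij}^{n^2}=\psi'_{ij}/\varepsilon(u_i^n,{u'_j}^n)\equiv
\psi'_{ij}/\varepsilon(z_i,z'_j)\pmod D.$$
Let $m_{ij}$ be integers such that $\sum m_{ij}\cL_{ij}=0$ in $\NS(B)$. The
bundles $\cL_{ij}$ are symmetric, so $\cL=\bigotimes\cL_{ij}^{2m_{ij}}$ is
trivial. Let $\sigma$ be a trivialisation of $\cL$ over $K$ compatible with
the rigidification at the origin. The pull-back of $\cL$ to $T_B$ has a
second trivialisation, induced by $\varepsilon$. The ratio of the two is an
invertible analytic function on $T_B$ equal to $1$ at the origin, hence a
character. Its value at $z$ lies in $D$. Therefore
$$\prod_{i,j}w_{ij}^{2n^2m_{ij}}\equiv
\Big(\bigotimes_{i,j}{\psi'_{ij}}^{2m_{ij}}\Big)\Big/\sigma(nR)\pmod D,$$
and the right hand side lies in $K^*$. So modulo $D$ the $w_{ij}$ span a
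space of dimension at most $\tau(M)$.
\end{proof}

\section{K3 surfaces}\label{k3}
Let $S$ be as in Theorem \ref{k3thm}, and let
$V\subset\H^2_\et(S_{\bar K},\Q_\ell(1))$ be the orthogonal complement to the
polarisation, so that $\dim V=21$. In this section we freely replace $K$ and
$L$ by finite extensions. We use the following results of Madapusi Pera.

By \cite{MP1} there is an abelian variety $A$ over $K$, the Kuga--Satake
variety of $S$, with a $\Gal(K)$-equivariant embedding
$V\subset\End(V_\ell(A))$. For $x,x'\in V$ the endomorphism $xx'+x'x$ is a
fixed non-zero multiple of the scalar $x\cdot x'$. Also, $S$ satisfies the
Tate conjecture \cite[Thm. 1]{MP1}.

The variety $A$ is given by a $K$-point of the integral model of a Shimura
variety for $\mathrm{GSpin}(19,2)$. By \cite[Thm. 1, Thm. 4.1.5]{MP2} this
model has a toroidal compactification whose boundary charts extend those in
characteristic zero. At $v$ our point specialises to the boundary. Monodromy
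at a cusp given by an isotropic plane has square zero on $V$, so our cusp is
given by an isotropic line. The chart at such a cusp is a torus embedding.
The rational cocharacters of its torus form the Lie algebra $\fu$ of the
unipotent radical of the stabiliser of the line, and the torus maps onto a
torsion translate of a subtorus in the Siegel chart. Explicitly, $A=T/Y$ is
totally degenerate, and there is a $\Q$-subspace
$\fu\subset\Hom(Y\otimes X,\Q)$ with the following two properties.

\smallskip

(i) If $m\in Y\otimes X$ is annihilated by $\fu$, then $\per(m)$ is a root of
unity.

\smallskip

(ii) Embed $\Hom(Y\otimes X,\Q_\ell(1))$ in $\End(V_\ell(A))$ by means of the
exact sequence
$$0\to\Hom(X,\Q_\ell(1))\to V_\ell(A)\to Y\otimes\Q_\ell\to0.\eqno{(8)}$$
Then $\fu\otimes\Q_\ell(1)$ is the space of commutators $[e,e^\perp]$ for a
non-zero isotropic vector $e\in V$.

\begin{prop}\label{k3rank}
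We have $\rk\Gamma(A)=20-\rho$.
\end{prop}
\begin{proof}
We can assume that all endomorphisms of $A$ and all divisor classes of $S$
are defined over $K$. By Zarhin's theorem \cite{Za} the Galois invariants of
$\End(V_\ell(A))$ are $\End(A)\otimes\Q_\ell$. Together with the Tate
conjecture for $S$ this gives
$$\rho-1=\dim\big(V\cap(\End(A)\otimes\Q_\ell)\big).\eqno{(9)}$$

Let $\fu'\subset\Hom(Y\otimes X,\Q)$ be the annihilator of the kernel of
$\per$. Then $\dim\fu'=\rk\Gamma(A)$, and $\fu'\subset\fu$ by (i). An
endomorphism of $T/Y$ is a pair $(\alpha,\beta)\in\End(Y)\times\End(X)$ such
that $\per(\alpha y\otimes x)=\per(y\otimes\beta x)$. So $\End(A)\otimes\Q$
is the space of rational pairs satisfying
$f(\alpha y\otimes x)=f(y\otimes\beta x)$ for all $f\in\fu'$.

Let $k$ be the residue field of $L$ and let $\phi\in\Gal(L)$ be a lift of
Frobenius. It acts on the outer terms of (8) by the scalars $|k|$ and $1$, so
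it splits this sequence. The endomorphisms of $V_\ell(A)$ that commute with
$\phi$ are then the $\ell$-adic pairs $(\alpha,\beta)$. It follows that
$\End(A)\otimes\Q_\ell$ is the common centraliser of $\phi$ and
$\fu'\otimes\Q_\ell(1)$ in $\End(V_\ell(A))$.

Conjugation by $\phi$ is a diagonalisable isometry of $V$ with eigenvalues in
$\{1,|k|,|k|^{-1}\}$, and it multiplies $[e,e^\perp]$ by $|k|$. Hence it
preserves the line $\Q_\ell e$ and acts on $e^\perp/\Q_\ell e$ by a scalar.
Being an isometry, this scalar is $\pm1$, hence $1$. So $\phi$ multiplies $e$
by $|k|$, and the space of invariants $V^\phi$ is a complement to $\Q_\ell e$
in $e^\perp$. It is non-degenerate of dimension $19$.

Write $\fu'\otimes\Q_\ell(1)=[e,W]$, where $W\subset V^\phi$ has dimension
$\dim\fu'$. For $x,x'\in V^\phi$ we have $[[e,x],x']=2(xx'+x'x)e$. So the
intersection in (9) is the orthogonal complement to $W$ in $V^\phi$. Thus
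$\rho-1=19-\rk\Gamma(A)$.
\end{proof}

\section{Algebraic independence}\label{final}

\begin{proof}[Proof of Theorem \ref{andre}]
Let $F=K(\Gamma(M))$ and $d=\trdeg_{\F_p}F$. Some period of $A$ has non-zero
valuation, so $d\ge1$. By Lemma \ref{local} the image of $\per-\kappa$ is
contained in the group $H$ of Proposition \ref{ax}. Propositions \ref{lower}
and \ref{ax} now give $\delta(M)\le\rk H\le d-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groth}]
Let $\gamma_1,\dots,\gamma_h\in\Gamma(M)$ be any basis of the span of
$\Gamma(M)$ in $\bar L^*/\bar K^*$. Then $K(\Gamma(M))$ is algebraic over
$K(\gamma_1,\dots,\gamma_h)$. Theorem \ref{andre} and Proposition \ref{upper}
give
$$\delta(M)\le\trdeg_KK(\Gamma(M))\le h\le\delta(M).$$
So we have equalities, and the $\gamma_i$ are algebraically independent over
$K$. Any family in $\Gamma(M)$ that is independent modulo $\bar K^*$ is part
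of such a basis. For the last statement take $r=s=0$. Then $K(\Gamma(A))$ has
transcendence degree $\rk\Gamma(A)$ over $K$, so every maximal
multiplicatively independent family in $\Gamma(A)$ is a transcendence basis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Let $\cG$ be the identity component of the Zariski closure of the image of
$\Gal(K)$ in $\GL(V_p(A))$. Apply Proposition \ref{idem} over the finite
extensions of $K$. For $A$ it shows that $\cG$ acts irreducibly. For
$A\times A$ it shows that the graph of an endomorphism commuting with $\cG$
is the kernel of a $2\times2$ matrix over $\Q_p$, so the endomorphism is a
scalar. Thus the action is absolutely irreducible.

The $g$ eigenvalues of the given Frobenius on $V_p(A)$ are multiplicatively
independent, so $\cG$ contains a maximal torus of $\GL(V_p(A))$. Over
$\bar\Q_p$ the Lie algebra of $\cG$ is therefore spanned by matrix units,
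including all diagonal ones. Such a Lie algebra is closed under
multiplication, so $\cG=\GL(V_p(A))$ by Burnside's theorem.

A polarisation $\lambda$ embeds the irreducible Galois module
$\mathrm{Sym}^2V_p(A)$ in $V_p(A)\otimes V_p(A^t)$. Consider the pairing
$\kappa$ for $F=K$. Since $\mu_A(y,\lambda y)\ne0$ for non-zero $y\in Y$,
Lemma \ref{local} shows that $\kappa$ is non-zero on this submodule, hence
injective on it. By Proposition \ref{ax} with $d=1$, its image in
$\widehat{\Omega^*}_\Q$ still has dimension $g(g+1)/2$. By Lemma \ref{local}
this image lies in the span of $\Gamma(A)$. So $\rk\Gamma(A)=g(g+1)/2$, and
we conclude by Theorem \ref{groth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{theta}]
Let $F$ be the field generated over $\F_p(q,u_1,\dots,u_r)$ by the elements
in the statement. We must show that $\trdeg_{\F_p}F\ge(r+1)(r+2)/2+1$. We may
replace $L$ by a finite extension. Put $\vartheta=\Theta/\Pi^3$. By the
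Jacobi triple product formula $\vartheta$ has simple zeros at the points of
$q^\Z$ and no others, and
$$\vartheta(qu)=-\vartheta(u)/u,\qquad
\lim_{u\to1}\vartheta(u)/(1-u)=1.$$

Let $C=\G_m/q^\Z$ be the Tate curve, with invariant $J$ and differential
$\omega=du/u$. Choose a model of $C$ over $\F_p(J)$ with a differential
$\omega_0$, and write $\omega=c\,\omega_0$. The Hasse invariant of
$(C,\omega)$ is $1$, so $c^{p-1}\in\F_p(J)$. Thus $(C,\omega)$ is defined
over the global field $K_0=\F_p(J,c)$. Its discriminant $q\Pi^{24}\in K_0$
has positive valuation, so $K_0$ is algebraic over $\F_p(q\Pi^{24})$. Hence
$K_0\subset\bar F$.

The function $u\vartheta(u^2)/\vartheta(u)^4$ is a non-constant rational
function on $C$ with divisor $[2]^*(O)-4(O)$. Its leading coefficient at $O$
with respect to $\omega$ lies in $\F_p$, so it is defined over $K_0$. Its
value at the image $P_i$ of $u_i$ lies in $F$. Hence
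$K=K_0(P_1,\dots,P_r)$ is contained in $\bar F$.

Let $G_j=(\G_m\times\G_m)/(q,u_j)^\Z$, an extension of $C$ by $\G_m$. The
function
$$f_j(u,z)=z\,\frac{\vartheta(uu_j)}{\vartheta(u)\vartheta(u_j)}$$
descends to a rational function on $G_j$, homogeneous of degree one for
$\G_m$. Its divisor is the pull-back of $(-P_j)-(O)$. So $G_j$ is defined
over $K$, and it is classified by $Q_j=P_j$ for a suitable identification
$C^t=C$ that does not depend on $j$. The leading term of $f_j$ at the origin
is $z/(1-u)$, so $f_j$ is also defined over $K$.

Let $G$ be the fibre product of the $G_j$ over $C$. Define $M=[\Z^r\to G]$ by
sending the $i$-th basis vector to the point above $P_i$ where all $f_j$ take
the value $1$. This point exists because $P_i\ne O,-P_j$, and it is
$K$-rational. The group $\Gamma(M)$ is generated by $q$, the $u_i$, and the
elements $\vartheta(u_i)\vartheta(u_j)/\vartheta(u_iu_j)$. Hence
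$K(\Gamma(M))\subset\bar F$.

The points $P_i$ are linearly independent over $\End(C)=\Z$. So $B$ is the
diagonal $C^r\subset C^r\times C^r$. By (4) the form $h_{\cL_{ij}}$ is a
non-zero multiple of $y_iy_j$, so $\tau(M)=r(r+1)/2$. Thus
$$\delta(M)=1+r+r(r+1)/2=(r+1)(r+2)/2,$$
and Theorem \ref{andre} gives the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{k3thm}]
Apply Theorem \ref{groth} to the Kuga--Satake variety $A$ of $S$. The
transcendence degree equals $\rk\Gamma(A)$, which is $20-\rho$ by Proposition
\ref{k3rank}.
\end{proof}

\end{document}
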